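\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm]{geometry}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\bu{\mathbf{u}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[On kissing numbers and maximal spherical codes]{On kissing numbers and maximal spherical codes\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, with a larger constant, of the theorem of Jenssen, Joos, and Perkins that the Chabauty--Shannon--Wyner bound for kissing numbers and spherical codes can be improved by a factor linear in the dimension $d$. We show that any covering of the sphere by caps of a fixed acute radius has density at least $(e^{-3/2}-o(1))d$, so that every maximal code achieves the improvement. The proof uses a triangulation, the divergence theorem, and the non-negativity of squares.
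\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kissing numbers}

Let $K(d)$ be the kissing number of $\R^d$: the largest number of unit balls with disjoint interiors that can all be tangent to one further unit ball. Equivalently, $K(d)$ is the largest number of unit vectors with pairwise angles at least $\pi/3$. If no vector can be added to such a set, then the caps of angular radius $\pi/3$ around its members cover the unit sphere. Comparing areas gives the bound of Chabauty~\cite{Cha}, Shannon~\cite{Sha}, and Wyner~\cite{Wyn},
\begin{align}
\label{eqKiss}
K(d) &\ge (1+o(1)) \sqrt{\frac{3\pi d}{8}} \left(\frac{2}{\sqrt 3}\right)^{d} \, .
\end{align}
The known upper bounds, such as that of Kabatyanskii and Levenshtein~\cite{KL}, are larger by an exponential factor.

Jenssen, Joos, and Perkins~\cite{JJP} gained a factor of order $d$ over~\eqref{eqKiss} by analyzing a model from statistical physics. We show that no special construction is needed. The factor is lost in the comparison of areas, and it can be recovered there.

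\begin{theorem}
\label{thmKissing}
As $d\to\infty$,
\begin{align*}
K(d) &\ge (1+o(1)) \sqrt{\frac{3\pi}{8}} \, e^{-3/2} \cdot d^{3/2} \left(\frac{2}{\sqrt 3}\right)^{d} \, .
\end{align*}
\end{theorem}

The leading constant is about $0.242$. The one in~\cite[Theorem~1]{JJP} is about $0.064$.

\subsection{Spherical codes}

Write $S_{d-1}$ for the unit sphere in $\R^d$. A set $X\subset S_{d-1}$ is a \textit{spherical code of angle $\theta$} if $\langle x,y\rangle\le\cos\theta$ for all distinct $x,y\in X$, and $A(d,\theta)$ is the largest size of such a set. Thus $K(d)=A(d,\pi/3)$. Throughout, $\theta\in(0,\pi/2)$ is fixed, we put $c=\cos\theta$, and $o(1)$ denotes a function of $d$ and $\theta$ that tends to $0$ as $d\to\infty$.

Let $s$ be the uniform probability measure on $S_{d-1}$, and let $s_d(\theta)$ be the measure of the cap $C_\theta(x)=\{u\in S_{d-1}:\langle u,x\rangle\ge c\}$. We use two standard facts (see~\cite{Sha}). For a unit vector $x$, the density of $\langle u,x\rangle$ under $s$ is $\kappa_d(1-a^2)^{(d-3)/2}$ for $a\in(-1,1)$, where $\kappa_d=(1+o(1))\sqrt{d/(2\pi)}$; and
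\begin{align}
\label{eqCap}
s_d(\theta) &= (1+o(1))\,\frac{\kappa_d\sin^{d-1}\theta}{cd} \, .
\end{align}
The general form of~\eqref{eqKiss} is $A(d,\theta)\ge 1/s_d(\theta)$.

\begin{theorem}
\label{thmCodes}
For each fixed $\theta\in(0,\pi/2)$,
\begin{align*}
A(d,\theta) &\ge (1+o(1))\,\frac{e^{-3/2}\cdot d}{s_d(\theta)} \, .
\end{align*}
\end{theorem}

Theorem~\ref{thmKissing} is the case $\theta=\pi/3$, by~\eqref{eqCap}. The bound of~\cite[Theorem~2]{JJP} has the same form, with $e^{-3/2}$ replaced by
\begin{align*}
c_\theta &= \log\frac{\sin^2\theta}{\sqrt{(1-c)^2(1+2c)}} = \frac12\log\left(1+\frac{c^2}{1+2c}\right) \le \frac16 < e^{-3/2} \, .
\end{align*}
Theorem~\ref{thmCodes} therefore implies it for every $\theta\in(0,\pi/2)$.

\subsection{On coverings of the sphere}

Call a finite set $X\subset S_{d-1}$ a \textit{$\theta$-covering} if the caps $C_\theta(x)$, $x\in X$, cover $S_{d-1}$. Its \textit{density} is $|X|\cdot s_d(\theta)$.

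\begin{theorem}
\label{thmCover}
For each fixed $\theta\in(0,\pi/2)$, every $\theta$-covering of $S_{d-1}$ has density at least $(1+o(1))\,e^{-3/2}\cdot d$.
\end{theorem}

A code of angle $\theta$ that is maximal under inclusion is a $\theta$-covering, since an uncovered point could be added to it. So Theorem~\ref{thmCover} implies Theorem~\ref{thmCodes}, and shows that every maximal code attains that bound. Theorem~\ref{thmCover} is sharp up to a factor $O(\log d)$, because B\"or\"oczky and Wintsche~\cite{BW} proved that $\theta$-coverings of density $O(d\log d)$ exist.

\subsection{Method of proof}

The convex hull of a $\theta$-covering $X$ cuts the sphere into simplices of circumradius at most $\theta$, each having $d$ vertices in $X$. We show that a random point of such a simplex has inner product at least $\cos\theta-O(1/d)$ with the vertices, on average. In this averaged sense, caps of radius $\theta+O(1/d)$ cover the sphere $\Omega(d)$ times, although they are only a constant factor larger in area than the original caps. To make this precise we integrate $\sum_{x\in X}(\langle u,x\rangle-\beta)_+$ over the sphere, where $r_+=\max\{r,0\}$ and $\beta$ is slightly less than $\cos\theta$.

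\subsection{Related work}

The closest antecedent of our argument is the theorem of Coxeter, Few, and Rogers~\cite{CFR} that coverings of $\R^d$ by equal balls have density at least $(1+o(1))e^{-3/2}d$. The idea of working one Delone simplex at a time is theirs. They compare the sum of the solid angles of a Euclidean simplex with its volume, and Lemma~\ref{lemSimplex} below takes the place of that comparison. Jenssen, Joos, and Perkins~\cite[Section~1.5]{JJP} observed that a spherical version of the theorem would give a linear improvement for codes, and recorded it as an open problem, following~\cite[p.~199]{Bor}. Theorem~\ref{thmCover} solves this problem for fixed $\theta$; we know of no earlier solution. Jones and McPartlon~\cite{JM} gave covering lower bounds for very large caps, whose radius tends to $\pi/2$. We do not prove the exact simplex bound of~\cite[Conjecture~6.7.3]{Bor}.

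The proof in~\cite{JJP} studies a Gibbs point process through its spatial Markov property, together with an estimate for the intersection of two caps. It also bounds the expected size of the random code and the measure of the set of large codes, which we do not consider. Kim, Liu, and Tran~\cite{KLT} gave a short proof of the linear improvement by discretizing the sphere and applying results on independent sets in locally sparse graphs, an approach that goes back to~\cite{JV,KLV}. Our proof needs no point process, discretization, graph theory, or estimate on cap intersections.

Gil Fern\'andez, Kim, Liu, and Pikhurko~\cite{GKLP} raised $c_\theta$ to $\frac12\log(1+\cos\theta)$. This is less than $e^{-3/2}$ at $\theta=\pi/3$ and greater for small $\theta$. Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} used a nibble argument to prove $A(d,\theta)\ge(1-o(1))\,d\log d/(2s_d(\theta))$. Their bound is stronger than Theorem~\ref{thmCodes}; the contribution here is the simplicity of the proof and the fact that it applies to all coverings.

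\section{The Delone triangulation}

A \textit{spherical simplex} is a set of the form
\begin{align*}
T &= S_{d-1}\cap\{t_1x_1+\dots+t_dx_d : t_1,\dots,t_d\ge0\} \, ,
\end{align*}
where the \textit{vertices} $x_1,\dots,x_d$ are linearly independent unit vectors. We call $T$ a \textit{$\theta$-simplex} if there is a vector $z$ with
\begin{align}
\label{eqZ}
\|z\|\le1 \qquad\text{and}\qquad \langle z,x_i\rangle=c \quad\text{for all } i \, .
\end{align}
Geometrically, this says that the circumradius of $T$ is at most $\theta$. The following construction is classical.

\begin{lemma}
\label{lemTiling}
If $X$ is a $\theta$-covering, then $S_{d-1}$ can be partitioned, up to null sets, into finitely many $\theta$-simplices with vertices in $X$.
\end{lemma}

\begin{proof}
For every unit vector $v$, the covering property gives $h(v):=\max_{x\in X}\langle v,x\rangle\ge c>0$. Hence the convex hull of $X$ is a polytope with the origin in its interior. Triangulate each facet without adding vertices, and project the resulting simplices radially onto $S_{d-1}$. The images cover the sphere and overlap in null sets. If a simplex lies in the facet with outer unit normal $v$, then its $d$ vertices are affinely independent points of the hyperplane $\{y:\langle v,y\rangle=h(v)\}$. This hyperplane misses the origin, so they are linearly independent, and $z=cv/h(v)$ satisfies~\eqref{eqZ}.
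\end{proof}

\section{A lower bound on the density of a covering}

Let $T$ be a spherical simplex with vertices $x_1,\dots,x_d$. Define linear functions $t_i$ and $a_i$ on $\R^d$ by
\begin{align*}
y=\sum_{i=1}^d t_i(y)\,x_i \qquad\text{and}\qquad a_i(y)=\langle y,x_i\rangle \, .
\end{align*}
Let $\bu$ be a uniformly random point of $T$, and abbreviate $\E[f(\bu)]$ to $\E[f]$.

\begin{lemma}
\label{lemMoments}
For each $i$,
\begin{align*}
\E[t_ia_i]=\frac1d \qquad\text{and}\qquad \E[t_ia_i^2]=\frac{\E[a_i]+\E[t_i]}{d+1} \, .
\end{align*}
\end{lemma}

\begin{proof}
For $k\in\{1,2\}$, apply the divergence theorem to the vector field $t_ia_i^{k-1}x_i$ on the convex body $R=\{ru:0\le r\le1,\ u\in T\}$. The field vanishes on the hyperplane $\{t_i=0\}$ and is parallel to $\{t_j=0\}$ for $j\ne i$, so its only flux is through $T$, where the outer normal at $u$ is $u$. Since $t_i(x_i)=a_i(x_i)=1$, its divergence is $g=1$ for $k=1$ and $g=a_i+t_i$ for $k=2$. As $g$ is homogeneous of degree $k-1$, polar coordinates give
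\begin{align*}
\int_T t_ia_i^k = \int_R g = \frac{1}{d+k-1}\int_T g \, ,
\end{align*}
where the integrals over $T$ are with respect to ordinary surface area. Divide by the area of $T$.
\end{proof}

The next lemma is the main step.

\begin{lemma}
\label{lemSimplex}
If $T$ is a $\theta$-simplex and $d\ge2/c^4$, then
\begin{align*}
\sum_{i=1}^d\E[a_i] &\ge cd-\frac{\sin^2\theta}{2c}-\frac1d \, .
\end{align*}
\end{lemma}

\begin{proof}
Take $z$ as in~\eqref{eqZ}. Put $\tau_i=\E[t_i]\ge0$ and $m=\E[\bu]=\sum_i\tau_ix_i$, and let
\begin{align*}
b_i=2c-\E[a_i]=\langle 2z-m,x_i\rangle \, , \qquad M=1+\frac{c^2d^2}{d+1}=c^2d+\sin^2\theta+\frac{c^2}{d+1} \, .
\end{align*}
It suffices to show that $\sum_ib_i\le cd+\frac{\sin^2\theta}{2c}+\frac1d$. We use two squares. First, $t_i\ge0$ on $T$, so Lemma~\ref{lemMoments} gives
\begin{align}
\label{eqSquare1}
0 &\le (d+1)\,\E\left[t_i\Big(a_i-\frac{cd}{d+1}\Big)^2\right] = \E[a_i]+\tau_i-2c+\frac{c^2d^2}{d+1}\,\tau_i = M\tau_i-b_i \, .
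\end{align}
Second,
\begin{align}
\label{eqSquare2}
\sum_i\tau_ib_i &= \langle 2z-m,m\rangle = \|z\|^2-\|m-z\|^2 \le 1 \, .
\end{align}

Suppose that every $b_i$ is non-negative, as is automatic when $\theta\le\pi/3$. Multiplying~\eqref{eqSquare1} by $b_i$, summing, and using~\eqref{eqSquare2}, we get $\sum_ib_i^2\le M$. Hence
\begin{align*}
\sum_ib_i &\le \sum_i\frac{c^2+b_i^2}{2c} \le \frac{c^2d+M}{2c} \le cd+\frac{\sin^2\theta}{2c}+\frac1d \, .
\end{align*}

If instead $b_j<0$ for some $j$, then $\|m-z\|\ge\langle m-z,x_j\rangle=c-b_j>c$. Since $\|m\|\le1$ and $\|z\|\le1$, it follows that $c\sum_i\tau_i=\langle m,z\rangle\le1-c^2/2$. By~\eqref{eqSquare1} and the assumption $c^4d\ge2$,
\begin{align*}
\sum_ib_i &\le M\sum_i\tau_i \le \frac{(c^2d+1)(1-c^2/2)}{c} \le cd \, . \qedhere
\end{align*}
\end{proof}

It remains to integrate over the sphere.

\begin{proof}[Proof of Theorem~\ref{thmCover}]
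Let $X$ be a $\theta$-covering, and set
\begin{align*}
\beta=c-\frac{3\sin^2\theta}{2cd} \qquad\text{and}\qquad F(u)=\sum_{x\in X}\big(\langle u,x\rangle-\beta\big)_+ \, .
\end{align*}
Take $d$ large enough that $\beta>0$ and $d\ge2/c^4$. For each simplex $T$ given by Lemma~\ref{lemTiling}, keeping only the terms of $F$ that come from its vertices shows that $F\ge\sum_{i=1}^d(a_i-\beta)$. By Lemma~\ref{lemSimplex}, the mean of $F$ over $T$ is at least $\sin^2\theta/c-1/d$. The simplices partition the sphere, so
\begin{align}
\label{eqLower}
\int_{S_{d-1}}F\,ds &\ge \frac{\sin^2\theta}{c}-\frac1d \, .
\end{align}

On the other hand, the $|X|$ terms of $F$ all have the same integral $I$. Using $a-\beta\le a(a^2-\beta^2)/(2\beta^2)$ for $a\ge\beta$, and then substituting $w=1-a^2$, we find
\begin{align*}
I &= \kappa_d\int_\beta^1(a-\beta)(1-a^2)^{(d-3)/2}\,da \\
&\le \frac{\kappa_d}{4\beta^2}\int_0^{1-\beta^2}(1-\beta^2-w)\,w^{(d-3)/2}\,dw
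= \frac{\kappa_d\,(1-\beta^2)^{(d+1)/2}}{\beta^2(d^2-1)} \, .
\end{align*}
Now $\beta\to c$ and $1-\beta^2\le(1+3/d)\sin^2\theta$, so~\eqref{eqCap} gives
\begin{align*}
\int_{S_{d-1}}F\,ds = |X|\cdot I &\le (1+o(1))\,\frac{e^{3/2}}{d}\cdot\frac{\sin^2\theta}{c}\cdot|X|\,s_d(\theta) \, .
\end{align*}
Comparing this with~\eqref{eqLower} yields $|X|\,s_d(\theta)\ge(1+o(1))\,e^{-3/2}d$.
\end{proof}

\end{document}
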